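# Optimal and robust density estimation on arbitrary models: a converse to Fano's lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Upper bounds for density estimation in Hellinger loss come from entropy or empirical processes, and lower bounds from Fano's lemma. General results matching the two need conditions comparing the Kullback–Leibler divergence with the Hellinger distance. We prove three results that need no such condition.

1. For every model of polynomial entropy, the best rate exponent in an oracle inequality is the one given by Fano's lemma. For $M$ simple hypotheses, Fano's lemma gives the sample complexity within a factor $\log\log M$.
2. For every model, compact or not, the cumulative minimax risk equals a sample-compression version of entropy, up to a logarithm.
3. Every estimator with exponential deviation bounds on a model can be made robust at the cost of universal constants.

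## 1. Introduction

### 1.1 Setting and previous work

Let $\mathcal P$ be the set of probability densities with respect to a $\sigma$-finite measure on a standard Borel space, and let $h^2(p,q)=\frac12\int(\sqrt p-\sqrt q)^2$. A *model* is any nonempty $S\subset\mathcal P$. Estimators are jointly measurable and take values in $\mathcal P$. The letters $C,c$ denote positive universal constants.

For $n$ i.i.d. observations and $A\ge1$, put
$$R_n(S)=\inf_{\hat p}\sup_{p\in S}\mathbb E_p h^2(\hat p,p),\qquad R^A_n(S)=\inf_{\hat p}\sup_{p\in\mathcal P}\big\{\mathbb E_p h^2(\hat p,p)-A\,h^2(p,S)\big\}.$$
Thus $R_n$ is the minimax risk, and $R_n^A$ is the best remainder in an oracle inequality with constant $A$.

Baraud, Birgé and Sart [1, §1.2 and §1.3.3] introduced $\rho$-estimation as a step towards two questions.

* **Universality.** Is there, on every model, an estimator that is both optimal and robust?
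* **Dimension.** Is there a notion of dimension that bounds the optimal risk from both sides on general models? (See also [11].)

The best general upper bounds use local Hellinger entropy [3, 4, 5] or the empirical-process and VC dimensions of $\rho$-estimation [1, 2]; see [10] for a recent alternative. General matching lower bounds require $\mathrm{KL}$ to be nearly comparable to $h^2$, on the model or on a large part of it [4, 6, 7, 8, 9]. Without this, entropy can give the wrong answer [4].

Two negative results are known. No scale-free dimension characterizes distribution learning [12]. Some learnable models satisfy no oracle inequality [13], because a rare atom may reveal the parameter and a small perturbation removes it. So $R_n$ and $R_n^A$ must be treated separately.

Our estimators are robust in a strong sense. Let $X_1,\dots,X_N$ have an *arbitrary* joint density, let $p_t$ be the conditional density of $X_t$ given the past, and put
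$$\Delta(p)=\frac1N\,\mathbb E\sum_{t=1}^N h^2(p_t,p).$$
Call $\hat p$ **$(A,\varepsilon)$-robust on $S$** if
$$\mathbb E h^2(\hat p,p)\le A\big(\varepsilon^2+\Delta(p)\big)\quad\text{for every joint density and every }p\in S.\tag{1}$$
By the triangle inequality, (1) implies $R_N^{4A}(S)\le2A\varepsilon^2$. We show in Section 2 that for independent observations it also implies
$$\mathbb P\big[h^2(\hat p,p)>A(\varepsilon^2+2\Delta(p)+\xi/N)\big]\le e^{-\xi}\qquad(\xi>0),\tag{2}$$
which is the form of guarantee proved for $\rho$-estimators.

### 1.2 A converse to Fano's lemma

For $K\ge1$, define the **Fano radius** $\varphi_K(n)$ of $S$ as the supremum of those $\delta>0$ for which there are $M\ge2$ and $q_1,\dots,q_M,r\in\mathcal P$ with
$$h(q_i,S)\le\delta,\qquad h(q_i,q_j)\ge K\delta\ \ (i\ne j),\qquad n\,\mathrm{KL}(q_i\|r)\le\log M.\tag{3}$$
Here $\sup\emptyset=0$.

Birgé's metric dimension counts separated points in Hellinger balls. The Fano radius counts them in Kullback–Leibler balls, after allowing each point to move by $\delta$. It involves only the law of one observation.

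For totally bounded $S$, let $H(\eta)$ be the logarithm of the size of a smallest $\eta$-net contained in $S$.

**Theorem 1.**

(a) *For every model, every $A\ge1$ and $K=6\sqrt A$, we have $R_n^A(S)\ge A\,\varphi_K(6n)^2$.*

(b) *Let $S$ be totally bounded, $K\ge1$, $\eta>\varphi_K(n)$ and $n\eta^2\ge1$. Put $G=e+H(\eta)/(n\eta^2)$. For all integers $J\ge1$ and*
$$N\ge10\,J\,G^{1/J}\,n,$$
*there is an estimator based on $N$ observations that is $\big((CK)^{2J},\eta\big)$-robust on $S$.*

The classical covering argument needs about $Gn$ observations to reach accuracy $\eta$. With $J=\lceil\sqrt{\log G}\rceil$, Theorem 1 loses only a factor $\exp(O_K(\sqrt{\log G}))$ in sample size and in accuracy. Section 4 shows that a loss of this form is necessary.

**Corollary 2.** *Suppose $H(\eta)=O(\eta^{-b})$ for some $b<\infty$. Then*
$$\sup\{\alpha\le1:\ R_n^A(S)=O(n^{-\alpha})\text{ for some }A\}=\sup\{\alpha\le1:\ \varphi_K(n)^2=O(n^{-\alpha})\text{ for some }K\}.$$

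Section 6 gives models in which this exponent is $1$, while the exponent given by metric dimension is arbitrarily small and the VC index is infinite.

For finitely many hypotheses the loss is smaller. Let $S$ consist of $M\ge2$ distinct distributions. Let $n^*$ be the least sample size at which some test errs with probability at most $1/4$ under each of them. Put
$$F=\sup_{T\subset S,\ |T|\ge2}\ \sup_{r\in\mathcal P}\ \frac{\log|T|}{\max_{q\in T}\mathrm{KL}(q\|r)}.$$

**Theorem 3.** *We have $F/6\le n^*\le CF\log\log(2M)$. The factor $\log\log M$ cannot be improved.*

The classical pairwise Hellinger bounds determine $n^*$ only within a factor $\log M$. Tightness of Fano's bound for two hypotheses is studied in [16].

### 1.3 A dimension for the minimax risk of every model

A *decoder* $\psi$ maps a set $I\subset\{1,\dots,n\}$, the observations $X_I$ and an integer $i\ge1$ to a density. Define
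$$D_n(S)=\inf_\psi\sup_{p\in S}\mathbb E_p\min_{I,\,i}\Big\{n\,h^2\big(p,\psi(I,X_I,i)\big)+|I|\log n+\log i\Big\}.$$
If only $I=\emptyset$ is allowed, this is within a factor $2$ of the usual entropy bound $\inf_\eta\{n\eta^2+\log(\text{covering number at radius }\eta)\}$. So $D_n$ is an entropy in which the centres may depend on a few observations. Put $\Sigma_n=1+\sum_{t=0}^{n-1}R_t(S)$.

**Theorem 4.** *For every model,*
$$nR_{2n}(S)\le52D_n(S)+4\qquad\text{and}\qquad D_n(S)\le C\,\Sigma_n\log(en).$$
*Hence $\Sigma_n$ and $1+\max_{t\le n}D_t(S)$ agree within a factor $C\log(en)$. If $R_n\asymp n^{-\alpha}$ with $0\le\alpha<1$, then $R_n\lesssim D_n/n\lesssim R_n\log n$.*

That compression suffices for learning is due to Ashtiani et al. [14]. They conjectured a converse (Conjecture 6.2 in the arXiv version): if $m(\varepsilon)$ observations give accuracy $\varepsilon$, there is a compression of size about $\varepsilon^2m(\varepsilon)$. Theorem 4 proves the Hellinger form of this, with size $1+\max_{t\le n}tR_t$ up to logarithms.

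They stated the conjecture in total variation, where it is false. Consider the laws $(1-1/d)\delta_0+q/d$, with $q$ arbitrary on $\{1,\dots,d\}$. For $\varepsilon=c/d$ we have $\varepsilon^2m(\varepsilon)=O(1)$. An $\varepsilon$-cover needs $e^{\Omega(d)}$ elements, but $\tau$ points and $\tau$ bits produce only $e^{O(\tau\log d)}$ outputs.

**Corollary 5.** *Let $S^{(k)}$ be the set of all mixtures of $k$ elements of an arbitrary model $S$. Then*
$$R_{2n}(S^{(k)})\le\frac{Ck\log(en)}n\Big(1+\sum_{0\le t\le n/k}R_t(S)\Big).$$

Thus a rate $n^{-\alpha}$ with $\alpha<1$ for the components always gives $(k/n)^\alpha\log n$ for the mixtures. The earlier general reduction [15], in total variation, multiplies the sample size by $k\log k/\varepsilon^2$.

### 1.4 Exponential deviations imply robustness

**Theorem 6.** *From any estimator $T$ based on $n$ observations one can construct an estimator $\widetilde T$ based on $3n$ observations with the following property. For every joint density, every $p\in\mathcal P$ and every $a\in(0,1]$,*
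$$\mathbb E h^2(\widetilde T,p)\le\frac Ca\Big(\frac1n\log\mathbb E_pe^{anh^2(T,p)}+\Delta(p)\Big).$$

Suppose that $A\ge1$, $n\varepsilon^2\ge1$ and
$$\mathbb P_p\big[h^2(T,p)>A(\varepsilon^2+\xi/n)\big]\le e^{-\xi}\qquad(p\in S,\ \xi>0).$$
With $a=1/(2A)$, the logarithm in Theorem 6 is at most $n\varepsilon^2/2+\log2$. So $\widetilde T$ is $(CA,\varepsilon)$-robust on $S$. The converse is (2).

This answers the universality question for every model, provided optimality is measured by deviation bounds. Up to universal constants, the best bound attainable on the model is attainable robustly.

**Scope.** Our answers to the dimension question carry the logarithmic or subpolynomial losses stated above. The models are i.i.d. models, although the data in Theorems 1(b) and 6 need not be. We make no claim of computational efficiency.

## 2. A robust aggregation lemma

We use the joint convexity of $h^2$ and $\mathrm{KL}$, the bound $2h^2\le\mathrm{KL}$, the chain rule, and the variational inequality
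$$\int g\,dQ\le\mathrm{KL}(Q\|R)+\log\int e^g\,dR.\tag{4}$$
If $g\ge0$ has integral $1-\gamma\le1$, then convexity and $(1-\gamma)\log\frac1{1-\gamma}\le\gamma$ give
$$\mathrm{KL}(g+\gamma r\|r)\le\int g\log(g/r)+\gamma.\tag{5}$$

*Proof of (2).* Suppose the event in (2) has probability at least $e^{-\xi}$, and condition on it. The new law has divergence at most $\xi$ from the original product law. Its conditional densities $p_t'$ therefore satisfy $\mathbb E'\sum_th^2(p_t',p_t)\le\xi/2$. So its value of $\Delta(p)$ is at most $2\Delta(p)+\xi/N$. This contradicts (1) for the new law. ∎

**Lemma 7.** *For densities $p,f$,*
$$\int_{p>4f}p\le8h^2(p,f),\qquad\int_{p\le4f}p\log(p/f)\le18h^2(p,f).$$

*Proof.* On $\{p>4f\}$ we have $(\sqrt p-\sqrt f)^2\ge p/4$. On the complement,
$$p\log(p/f)\le(p-f)^2/f+(p-f)\le9(\sqrt p-\sqrt f)^2+(p-f),$$
and the integral of $p-f$ over this set is nonpositive. ∎

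**Lemma 8.** *Let $p,f,r$ be densities with $f/r$ bounded, where $0/0=1$. There is a density $q$, given by an explicit formula, such that*
$$h^2(q,f)\le3h^2(p,f),\qquad\mathrm{KL}(q\|r)\le2\int p\log\frac{1+f/r}2+12h^2(p,f).$$

*Proof.* Let $g=2pf/(p+f)$, with $g=0$ where $p+f=0$. Put
$$\gamma=1-\int g=\frac12\int\frac{(p-f)^2}{p+f}\le2h^2(p,f),\qquad q=g+\gamma r.$$
Since $g-f=f(p-f)/(p+f)$, we have $\int_{f>0}(g-f)^2/f\le2\gamma$. Consequently
$$h^2(q,f)\le1-\int\sqrt{gf}=\frac12\int(\sqrt g-\sqrt f)^2+\frac\gamma2\le\frac{3\gamma}2,$$
$$\int g\log(g/f)\le\int_{f>0}\frac{(g-f)^2}f+\int(g-f)\le\gamma.$$
For $\lambda\in[0,1]$ and $y\ge0$, inequality (4) on two points and $\mathrm{KL}\le\chi^2$ give
$$\log\frac{1+y}2\ge\lambda\log y-(2\lambda-1)^2.$$
Take $y=f/r$ and $\lambda=f/(p+f)$, multiply by $2p$ and integrate:
$$\int g\log(f/r)\le2\int p\log\frac{1+f/r}2+4\gamma.$$
Add the bound on $\int g\log(g/f)$ and apply (5). The total error is $6\gamma\le12h^2(p,f)$. ∎

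Given a countable family of densities $(f_i)$, a prior $\pi$ and a block of $m$ consecutive observations, define
$$w_1=\pi,\qquad r_t=\sum_iw_t(i)f_i,\qquad w_{t+1}(i)=w_t(i)\,\frac{1+f_i(X_t)/r_t(X_t)}2,\qquad\bar r=\frac1m\sum_{t=1}^mr_t,$$
where $t$ is counted within the block. Each $w_t$ is a probability. We call $\bar r$ the *aggregate*. The update is the Soft-Bayes rule of [17], and the averaging is that of Yang and Barron [7].

**Lemma 9.** *Let the family, the prior $\pi$ and a finitely supported probability $\rho\ll\pi$ be functions of the observations preceding the block. Fix $p\in\mathcal P$ and put*
$$s=\mathbb E\sum_i\rho(i)h^2(f_i,p)+\frac1m\mathbb E\sum_{t=1}^mh^2(p_t,p),\qquad\kappa=\mathbb E\,\mathrm{KL}(\rho\|\pi).$$
*There is a random density $\bar q$, determined by the end of the block, such that*
$$\mathbb Eh^2(\bar q,p)\le14s,\qquad\mathbb E\,\mathrm{KL}(\bar q\|\bar r)\le24s+\frac{2\kappa}m.$$
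*Moreover, $\mathbb Eh^2(\bar r,p)\le52s+2\kappa/m$.*

*Proof.* The update telescopes:
$$\sum_i\rho(i)\sum_t\log\frac{1+f_i(X_t)/r_t(X_t)}2=\sum_i\rho(i)\log\frac{w_{m+1}(i)}{\pi(i)}\le\mathrm{KL}(\rho\|\pi).$$
The logarithms on the left are bounded below. In expectation we may therefore replace each by its integral against $p_t$.

Let $q_{t,i}$ be given by Lemma 8 for $(p_t,f_i,r_t)$, and set $\bar q=m^{-1}\sum_{t,i}\rho(i)q_{t,i}$. The expected average of $h^2(p_t,f_i)$ is at most $2s$. Lemma 8 and convexity now give the bound on $\mathrm{KL}(\bar q\|\bar r)$.

The first bound follows from $h^2(q_{t,i},p)\le6h^2(p_t,f_i)+2h^2(f_i,p)$. The last follows from $h^2(\bar r,p)\le2h^2(\bar q,p)+\mathrm{KL}(\bar q\|\bar r)$. ∎

## 3. Proof of the converse to Fano's lemma

### 3.1 Lower bounds

Suppose $n\,\mathrm{KL}(q_i\|r)\le\frac16\log M$ for $i\le M$, and a test has average success probability $a$. Data processing and convexity give $\mathrm{kl}(a,1/M)\le\frac16\log M$, where $\mathrm{kl}$ is the binary divergence.

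But $\mathrm{kl}(3/4,1/M)>\frac16\log M$ for all $M\ge2$. This is a direct computation for $M=2$, and for $M\ge3$ the left side exceeds $\frac34\log M-0.57$. Hence $a<3/4$. This proves the lower bound in Theorem 3.

For Theorem 1(a), take a configuration (3) with $6n$ in place of $n$, and decode an estimator to the nearest $q_i$. Under some $q_i$, the estimator is at distance at least $K\delta/2$ from $q_i$ with probability at least $1/4$. So $R_n^A\ge(K^2/16-A)\delta^2\ge A\delta^2$. ∎

### 3.2 Finitely many hypotheses

The upper bounds alternate two steps. Aggregation over a list of log-size $H$ places the truth in a KL ball of radius about $H/m$. If Fano's lemma gives no obstruction beyond sample size $F$, that ball contains a list of log-size at most about $FH/m$. For $m$ a large multiple of $F$, the log-size shrinks geometrically. A similar geometric shrinking drives the proof of the threshold theorem in [20].

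*Proof of Theorem 3.* Taking $r$ to be the uniform mixture of $T$ shows that $F\ge1$. Use blocks of $m=\lceil32F\rceil$ observations, and start from any ranking of $S$. In each round:

1. Give the hypothesis of rank $k$ prior mass at least $1/(2k^2)$.
2. Compute the aggregate $\bar r$ on a fresh block.
3. Re-rank $S$ by increasing $\mathrm{KL}(\cdot\|\bar r)$.

Let $k_j$ be the rank of the true density $p$ after $j$ rounds. The definition of $F$, applied to the first $k_{j+1}$ hypotheses, gives $\log k_{j+1}\le F\,\mathrm{KL}(p\|\bar r)$.

Apply Lemma 9 with $\rho$ the point mass at $p$. Then $s=0$, so $\bar q=p$, and
$$\mathbb E\log k_{j+1}\le\frac{2F}m\big(2\,\mathbb E\log k_j+\log2\big)\le\frac18\mathbb E\log k_j+\frac{\log2}{16}.$$
Thus $\mathbb E\log k_j\le8^{-j}\log M+(\log2)/14$. Once $8^j\ge6\log_2M$, this is less than $(\log2)/4$. By Markov's inequality the top-ranked hypothesis is then correct with probability at least $3/4$.

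For sharpness, let $\theta\in\{0,1\}^d$, and let an observation reveal each coordinate independently with probability $1/2$. For $\theta$ uniform on a set $T$, Shearer's inequality shows that one observation carries mutual information at least $\frac12\log|T|$. Mutual information is at most $\max_{q\in T}\mathrm{KL}(q\|r)$, so $F\le2$.

For $\theta$ uniform on the cube, any test succeeds with probability at most $(1-2^{-n-1})^d$. Hence $n^*\ge\log_2d=\log_2\log_2M$. ∎

### 3.3 General models

Assume the hypotheses of Theorem 1(b). Fix an $\eta$-net $S_0\subset S$ with $\log|S_0|=H(\eta)$. The next lemma replaces the re-ranking step.

**Lemma 10.** *For each $r\in\mathcal P$ there is a probability $\pi_r$ on $S_0$ with the following property. For all $p\in S$ and all $q\in\mathcal P$ with $\mathrm{KL}(q\|r)<\infty$, some $f\in S_0$ satisfies*
$$h^2(f,p)\le64K^2\big(\eta^2+h^2(q,p)\big),\qquad\log\frac1{\pi_r(f)}\le2n\,\mathrm{KL}(q\|r)+nh^2(q,p)+3.$$

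*Proof.* For integers $a\ge0$ and $l\ge1$, put $\delta_a=2^a\eta$. Let $T_{a,l}$ be a maximal $K\delta_a$-separated subset of
$$\{q:\ h(q,S)\le\delta_a,\ n\,\mathrm{KL}(q\|r)\le l\}.$$
Since $\delta_a>\varphi_K(n)$, every such separated set has at most $e^l$ elements.

For each point of $T_{a,l}$, add mass $2^{-a-1}(2e)^{-l}$ to a nearest point of $S_0$, which is within distance $\delta_a+\eta$. The total mass is at most $1$. Distribute the remainder uniformly to obtain $\pi_r$.

Given $p$ and $q$, take the least $a$ with $\delta_a\ge h(q,p)$, and take $l=\lfloor n\,\mathrm{KL}(q\|r)\rfloor+1$. Some point of $T_{a,l}$ is within $K\delta_a$ of $q$. Its image $f\in S_0$ satisfies $h(f,p)\le(K+3)\delta_a\le4K\delta_a$. Since $\delta_a^2\le\eta^2+4h^2(q,p)$, the first bound follows.

Also $\log(1/\pi_r(f))\le a+2n\,\mathrm{KL}(q\|r)+3$. If $a\ge1$, then $a\le4^{a-1}\le h^2(q,p)/\eta^2\le nh^2(q,p)$. ∎

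**The estimator.** Form $J+1$ consecutive blocks, numbered $0,\dots,J$, each of length
$$m=\lfloor N/(J+1)\rfloor\ge4nG^{1/J}.$$
Let $\pi_0$ be uniform on $S_0$. On block $j$:

1. Compute the aggregate $\bar r_j$ of $S_0$ with prior $\pi_j$.
2. Round its mixture weights up to multiples of $1/(n|S_0|)$ and renormalize, obtaining $r_j'$.
3. Put $\pi_{j+1}=\pi_{r_j'}$.

Output $\bar r_J$.

The rounding ensures measurability, since only finitely many priors occur. It gives $\bar r_j\le(1+1/n)r_j'$, and so $n\,\mathrm{KL}(q\|r_j')\le n\,\mathrm{KL}(q\|\bar r_j)+1$ for all $q$.

*Proof of Theorem 1(b).* Fix a joint density and $p\in S$. Put $u=\eta^2+(N/m)\Delta(p)$. For the analysis we construct random elements $f_j\in S_0$, each determined before block $j$, and track
$$a_j=u+\mathbb Eh^2(f_j,p),\qquad b_j=\frac1n\mathbb E\log\frac1{\pi_j(f_j)}.$$
Choose $f_0$ within $\eta$ of $p$. Then $a_0\le2u$ and $b_0=H(\eta)/n\le Gu$.

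Apply Lemma 9 to block $j$, with $\rho$ the point mass at $f_j$. There $s\le a_j-\eta^2$ and $\kappa=nb_j$, and we obtain a density $\bar q_j$. Let $f_{j+1}$ be the first element of $S_0$ satisfying Lemma 10 for $(p,\bar q_j,r_j')$. Using $1/n\le\eta^2$, we get
$$a_{j+1}\le u+64K^2\big(\eta^2+14(a_j-\eta^2)\big)\le900K^2a_j,$$
$$b_{j+1}\le\frac{4n}mb_j+(48+14)(a_j-\eta^2)+\frac5n\le G^{-1/J}b_j+62a_j.$$
Hence $a_j\le2(30K)^{2j}u$, and
$$b_J\le u+62\sum_{j<J}a_j\le(30K)^{2J}u.$$
The last assertion of Lemma 9, applied to block $J$, gives
$$\mathbb Eh^2(\bar r_J,p)\le52a_J+\frac{2n}mb_J\le105(30K)^{2J}u.$$
Finally $N/m\le2(J+1)$, so $u\le2(J+1)(\eta^2+\Delta(p))$. ∎

*Proof of Corollary 2.* Theorem 1(a) and the monotonicity of $\varphi_K$ give "$\le$".

Conversely, suppose $\varphi_K(n)^2=O(n^{-\alpha})$ with $0\le\alpha\le1$. Take $\eta^2$ to be a large multiple of $n^{-\alpha}$, so that $G=O(n^{b/2})$. For each fixed $J$, Theorem 1(b) gives an $A$ with $R_N^A=O(N^{-\alpha/(1+b/(2J))})$. Let $J\to\infty$. ∎

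## 4. The loss in Theorem 1 is necessary

**Proposition 11.** *For each integer $L\ge1$ there is a finite model $S$ such that*

* $\log\log|S|\le CL^2$;
* $\varphi_K(n)^2\le5/n$ *for all $n\ge1$ and $K\ge34$;*
* $R_n(S)\ge1/64$ *for $n\le2^{L-1}$.*

Suppose Theorem 1(b) held on this model for all $n$, with an integer $\lambda$ in place of both $10JG^{1/J}$ and $(CK)^{2J}$. Take $n=400\lambda$ and $\eta^2=6/n$. This gives $R_{400\lambda^2}<1/64$. Hence $\lambda\ge c2^{L/2}\ge c\exp(c\sqrt{\log G})$.

*Proof.* The model iterates Shamir's secret sharing [19]. Let $k=2^L$. Take finite fields with $|\mathbb F_1|=k^2$ and $|\mathbb F_{j+1}|=|\mathbb F_j|^k$. Identify $\mathbb F_{j+1}$, by any bijection, with the polynomials of degree less than $k$ over $\mathbb F_j$.

The parameter is such a polynomial $\theta_L$ over $\mathbb F_L$. It determines $\theta_{L-1},\dots,\theta_1$ through $\theta_{j-1}=\theta_j(0)$.

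An observation first chooses a level $j$ with probability $w_j$, where $w_j=2^{-j}$ for $j\le L$ and $w_{L+1}=2^{-L}$. At level $j\le L$ it is $(j,v,\theta_j(v))$, with $v$ uniform on $\mathbb F_j\setminus\{0\}$. At level $L+1$ it is $(L+1,\theta_L)$.

We have $\log|S|=k^L\log k^2$, which gives the first claim. Two distinct polynomials at level $j$ agree on a fraction at most $k/|\mathbb F_j|\le|\mathbb F_j|^{-1/2}$ of the points $v$.

*The risk.* Let $\theta_L$ be uniform and $n\le k/2$. With probability at least $1/2$, level $L+1$ is not observed. Fewer than $k$ values of a uniform polynomial at nonzero points are independent of its constant term, which is uniform. By downward induction on the level, $\theta_1(0)$ is then uniform and independent of the data.

So any guess of $\theta_1(0)$ fails with probability at least $1/4$. Laws with different $\theta_1$ are at distance at least $1/2$. Hence $R_n\ge\frac14\cdot\frac1{16}$.

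*The Fano radius.* Take a configuration (3) with $K\ge34$, and put $s=\max_i\mathrm{KL}(q_i\|r)$. Choose $p_i\in S$ within $\delta$ of $q_i$. The $p_i$ are at mutual distance at least $32\delta$.

Let $j\le L$ be the first level at which their polynomials are all distinct, and put $w=w_{j+1}$. Two of the $p_i$ agree on all levels before $j$. Their squared distance is at most $2^{1-j}\le4w$. Hence
$$\delta\le\sqrt w/16.\tag{6}$$

Let $Z$ be the set of observations of level $j+1$, and let $A_i\subset Z$ be the support of $p_i$ in $Z$. Then
$$p_i(A_i)=w,\qquad p_i(A_l)\le w/\sqrt M\quad(l\ne i).$$
Indeed, if $j=L$ the sets are disjoint. If $j<L$, the polynomials of level $j+1$ have distinct constant terms, so they are distinct and $M\le|\mathbb F_{j+1}|$.

In particular $h(p_1,p_2)\ge\sqrt w/2$. By (6), $\frac38\sqrt w\le h(q_1,q_2)\le\sqrt{2s}$, so $w\le15s$. For all densities $p,q$ and every event $B$,
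$$\big|\sqrt{p(B)}-\sqrt{q(B)}\big|\le\sqrt2\,h(p,q).\tag{7}$$
Thus $\sqrt{r(Z)}\le\sqrt w+\sqrt2\,\delta+\sqrt s\le6\sqrt s$.

Let $B_i$ consist of the points of $A_i$ lying in at most $4\sqrt M$ of the sets $A_l$. Under $p_i(\cdot\mid A_i)$, the expected number of such sets is at most $2\sqrt M$. So $p_i(B_i)\ge w/2$, and (6) and (7) give $q_i(B_i)\ge w/4$.

Since $\sum_ir(B_i)\le4\sqrt M\,r(Z)$, some $i$ has $r(B_i)\le144s/\sqrt M$. Apply (4) to $g=\frac12(\log M)\mathbf 1_{B_i}$:
$$\frac w8\log M\le s+\sqrt M\,r(B_i)\le145s\le\frac{145\log M}n.$$
By (6), $\delta^2\le w/256\le5/n$. ∎

## 5. Compression

The following proposition involves no model: it compresses an arbitrary sequence of estimators. We keep the observations that the current estimate badly underpredicts, as in mistake-based compression for classification [18], and simulate all the others.

**Proposition 12.** *Let $T_t$ be an estimator based on $t$ observations, for $0\le t<n$. There is a decoder $\psi$ with the following property. For each $p\in\mathcal P$, put $s=\sum_{t<n}\mathbb E_ph^2(T_t,p)$. Then there is a data-dependent pair $(I,i)$ with*
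$$\mathbb E_p|I|\le8s,\qquad\mathbb E_p\big[nh^2(p,\psi(I,X_I,i))+\log i\big]\le C(1+s)\log(en).$$

*Proof.* For a sequence $x$ of $n$ points, write $f_t^x=T_{t-1}(x_1,\dots,x_{t-1})$ and $\bar f^x=n^{-1}\sum_{t=1}^nf_t^x$.

*The decoder.* Given $(I,x_I)$, generate $Y_1,\dots,Y_n$ in order. Set $Y_t=x_t$ if $t\in I$, and otherwise draw $Y_t$ from $f_t^Y$. Let $\nu=\nu_{I,x_I}$ be the law of $\bar f^Y$.

We turn $\nu$ into a deterministic list. Fix a dense sequence in $\mathcal P$. For each integer $l\ge1$, put $\varepsilon_l=\sqrt{l/n}$ and scan the sequence. Keep a point if its closed $2\varepsilon_l$-ball has $\nu$-mass at least $e^{-l}$ and it is more than $4\varepsilon_l$ away from all points already kept for this $l$.

These balls are disjoint, so at most $e^l$ points are kept. Pad each list to length $\lfloor e^l\rfloor$ and concatenate the lists. Let $\psi(I,x_I,i)$ be the $i$-th entry. This construction is measurable and does not depend on $p$.

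Now fix $p$, and put
$$z_I=-\log\int e^{-nh^2(p,f)}\,\nu_{I,X_I}(df)\in[0,n],\qquad l=\lceil z_I\rceil+1.$$
The $\varepsilon_l$-ball around $p$ has mass at least $e^{-z_I}-e^{-l}\ge e^{-l}$. So any point of the dense sequence within $\varepsilon_l$ of $p$ satisfies the mass condition, and some kept point is within $5\varepsilon_l$ of $p$. Its index $i$ is at most $e^{l+1}$. Therefore
$$nh^2(p,\psi(I,X_I,i))+\log i\le26z_I+53.\tag{8}$$

*The choice of $I$.* For a fixed set $I$, let
$$V_I=\exp\big(z_I-nh^2(p,\bar f^X)\big)\prod_{t\notin I}\frac{f_t^X(X_t)}{p(X_t)}.$$
The simulated coordinates have joint density $\prod_{t\notin I}f_t^y(y_t)$. Hence $\mathbb E_p[V_I\mid X_I]\le1$. It follows that
$$\mathbb E_p\sum_In^{-|I|}V_I\le(1+1/n)^n\le e.$$
Now take the random set $I=\{t:\ p(X_t)>4f_t^X(X_t)\}$. Keep only its term in the sum and apply Jensen's inequality:
$$\mathbb E_pz_I\le1+\mathbb E_p|I|\log n+n\,\mathbb E_ph^2(p,\bar f^X)+\mathbb E_p\sum_{t\notin I}\log\frac{p(X_t)}{f_t^X(X_t)}.$$
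Lemma 7, applied conditionally on the past, gives $\mathbb E_p|I|\le8s$ and bounds the last term by $18s$. By convexity, $n\,\mathbb E_ph^2(p,\bar f^X)\le s$. Substitute in (8). ∎

*Proof of Theorem 4.* Choose $T_t$ with maximal risk on $S$ at most $R_t+2^{-t}$. Proposition 12 gives $D_n\le C\Sigma_n\log(en)$.

Conversely, given a decoder, form all the densities $\psi(I,X_I,i)$ from the first $n$ observations. Aggregate them on the next $n$, with a prior satisfying $\pi(I,i)\ge n^{-|I|}/(2ei^2)$. Apply Lemma 9 with $\rho$ the point mass at the minimizer in the definition of $D_n$. This gives $nR_{2n}\le52D_n+4$.

The remaining assertions follow by summing over $t$, since $R_t$ is nonincreasing. ∎

*Proof of Corollary 5.* With $T_t$ as above, let $\psi_m$ be the decoder of Proposition 12 for sample size $m$. From the first $n$ observations form all candidates
$$\sum_{j:\,n_j>0}\frac{n_j}n\,\psi_{n_j}(I_j,X_{I_j'},i_j).$$
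Here $\sum_jn_j=n$, $I_j\subset\{1,\dots,n_j\}$, $I_j'\subset\{1,\dots,n\}$ and $|I_j'|=|I_j|$.

For each $j$, encode $n_j$, $|I_j|$, the two sets and $i_j$. This gives a prior with
$$\log(1/\pi)\le\sum_{j=1}^k\big[(2+2|I_j|)\log(n+1)+2\log i_j+1\big].$$
Aggregate the candidates on the next $n$ observations.

Let $p=\sum_j\lambda_jg_j$ with $g_j\in S$. Condition on the latent component labels of the first $n$ observations, and let $n_j$ be the label counts. The observations with label $j$ are i.i.d. from $g_j$. Choose $(I_j,i_j)$ for them by Proposition 12, and let $I_j'$ be the positions of the kept observations in the whole sample.

By the triangle inequality and convexity, the resulting candidate $f$ satisfies
$$nh^2(p,f)\le n\sum_j\Big(\sqrt{\lambda_j}-\sqrt{n_j/n}\Big)^2+2\sum_{j:\,n_j>0}n_j\,h^2\big(g_j,\psi_{n_j}(I_j,X_{I_j'},i_j)\big).$$
The first term has expectation at most $n\sum_{\lambda_j>0}\operatorname{Var}(n_j/n)/\lambda_j\le k$. Lemma 9 and Proposition 12 therefore give
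$$n\,\mathbb Eh^2(\bar r,p)\le C\log(en)\,\mathbb E\sum_{j=1}^k\Big(1+\sum_{t<n_j}R_t\Big).$$
Since $R_t$ is nonincreasing and $\sum_jn_j=n$, we have $\sum_j\sum_{t<n_j}R_t\le k\sum_{t\le n/k}R_t$. ∎

## 6. Making an estimator robust

For each $n$-element subset $I$ of $\{1,\dots,2n\}$, let $f_I=T(X_I)$. Define $\widetilde T$ as the aggregate of these densities on the last $n$ observations, with the uniform prior $\pi$. Running a learner on subsets and selecting among its outputs was used for additive contamination in [13].

*Proof of Theorem 6.* Put $\Gamma=3n\Delta(p)$ and $\Lambda=\log\mathbb E_pe^{anh^2(T,p)}$. Call an index $t\le2n$ *bad* if $p_t(X_t)>4p(X_t)$. Let $B$ be the number of bad indices. Lemma 7 gives $\mathbb EB\le8\Gamma$.

Let $Y_t=X_t$ at the other indices. At a bad index, let $Y_t$ be an independent draw from $p$. Given the past of both sequences, $Y_t$ has density $g+\gamma p$, where $g=p_t\mathbf 1_{\{p_t\le4p\}}$ and $\gamma=1-\int g$.

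By (5) and Lemma 7, the divergence of this density from $p$ is at most $26h^2(p_t,p)$. The chain rule and convexity give $\mathrm{KL}(\mathrm{Law}(Y)\|p^{\otimes2n})\le26\Gamma$. Define
$$W=\sum_I\pi(I)\,e^{anh^2(T(Y_I),p)}\ge1.$$
Under $p^{\otimes2n}$ its mean is $e^\Lambda$. So (4) gives $\mathbb E\log W\le\Lambda+26\Gamma$.

If $B\le n/2$, let $\rho$ be uniform on the sets $I$ containing no bad index. Their proportion is
$$\prod_{i=0}^{B-1}\frac{n-i}{2n-i}\ge3^{-B},$$
and $X_I=Y_I$ for each of them. By Jensen's inequality,
$$\mathrm{KL}(\rho\|\pi)\le2B,\qquad an\sum_I\rho(I)h^2(f_I,p)\le2B+\log W.$$
If $B>n/2$, take $\rho=\pi$. Both inequalities still hold, because $h\le1$ and $W\ge1$.

Lemma 9 now applies with $\kappa\le16\Gamma$ and $ns\le(\Lambda+42\Gamma)/a+\Gamma$. It gives $n\,\mathbb Eh^2(\widetilde T,p)\le C(\Lambda+\Gamma)/a$. ∎

**An example where the earlier dimensions give the wrong exponent.** We use identifying atoms, as in [13]. Fix an integer $b\ge1$ and disjoint sets $Z_k$, $k\ge1$, with $|Z_k|=2^{bk}$. Add a point $0$, and a further point $x_\theta$ for each nonempty $\theta\subset Z_k$. Let $S$ consist of $\delta_0$ and the laws
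$$p_\theta=(1-2^{1-k})\delta_0+2^{-k}\delta_{x_\theta}+2^{-k}\,\mathrm{Unif}(\theta).$$
Then $H(\eta)=O(\eta^{-2b})$, and the VC-subgraph index is infinite.

The ball of squared radius $2^{1-k}$ around $\delta_0$ contains $2^{|Z_k|}-1$ points at mutual squared distance at least $2^{-k}$. So metric dimension gives only the rate $n^{-1/(b+1)}$.

Let $T=p_\theta$ if $x_\theta$ is observed, and $T=\delta_0$ if no such point is observed. Under $p_\theta$, this estimator errs with probability at most $e^{-n2^{-k}}$, and its loss is then at most $2^{1-k}$. So $\mathbb E_pe^{nh^2(T,p)/2}\le2$ on $S$.

By Theorem 6, $R_n^A(S)=O(1/n)$ for a universal $A$. By Theorem 1(a), $\varphi_K(n)^2=O(1/n)$ for a universal $K$.
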